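\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\Gal}[2]{\mathrm{Gal}(\mathrm{Cub}_{#1},{#1},{#2})}
\newcommand{\gch}{\mathsf{GCH}}
\newcommand{\zfc}{\mathsf{ZFC}}
\newcommand{\HH}{(\mathsf{H})}
\newcommand{\rest}{{\restriction}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bI}{\mathbb{I}}
\newcommand{\bJ}{\mathbb{J}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\DeclareMathOperator{\Add}{Add}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Ult}{Ult}
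\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}

\title{The global failure of Galvin's property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Galvin's property for the club filter can fail at every regular uncountable cardinal, and we find the exact consistency strength of this statement: for every $\delta$, stationarily many $\kappa$ with $o(\kappa)\geq\kappa^{++}+\delta$. This is also the exact strength of the failure at all successors of singular cardinals, and of the failure of $\gch$ everywhere. The results improve a theorem and answer a question of Benhamou, Garti, Gitik and Poveda.
\end{abstract}
\maketitle

\section{Introduction}

Let $\lambda$ be a regular uncountable cardinal and $\mathrm{Cub}_\lambda$ its club filter. The statement $\Gal{\lambda}{\lambda^+}$ says that every sequence of $\lambda^+$ many clubs of $\lambda$ has a subsequence of length $\lambda$ whose intersection is a club. When this is so we say that \emph{Galvin's property holds at $\lambda$}. Galvin proved that it holds whenever $\lambda^{<\lambda}=\lambda$ \cite{BHM}. So it holds at every inaccessible cardinal, and it can fail at $\mu^+$ only if $2^\mu>\mu^+$.

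Abraham and Shelah \cite{AS} forced its failure at the successor of a given regular cardinal. Using supercompactness, Benhamou, Garti and Poveda \cite{BGP} made it fail at the successor of every singular cardinal. Benhamou, Garti, Gitik and Poveda \cite[\S5.1]{BGGP} lowered the hypothesis to a $(\kappa+3)$-strong cardinal; in their model the property fails at each $\aleph_{4\cdot\xi+1}$. They left the exact strength of the global failure undetermined, and at the end of \cite[\S4]{BGGP} they asked whether the property can fail at infinitely many consecutive cardinals. For filters that merely extend the club filter no large cardinals are needed, as Benhamou \cite{Ben} later showed.

In this paper we obtain the failure at all regular uncountable cardinals, from the optimal hypothesis. The configuration we produce is
\[
(\star)\qquad
\begin{array}{l}
\Gal{\lambda}{\lambda^+}\text{ fails for every regular uncountable }\lambda,\\
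\text{and }2^\mu=\mu^{++}\text{ for every infinite cardinal }\mu.
\end{array}
\]
Call a $(\kappa,\kappa^{++})$-extender $E$ \emph{strong} if $H(\kappa^{++})\subseteq\Ult(V,E)$. A sequence of extenders is \emph{Mitchell increasing} if each of them belongs to the ultrapower by each later one. Our hypothesis is the following scheme:
\[
\HH\qquad
\begin{array}{l}
\text{for every ordinal $\delta$, every definable club class of ordinals}\\
\text{contains some $\kappa>\delta$ that carries a Mitchell increasing}\\
\text{$\delta$-sequence of strong extenders.}
\end{array}
\]
In core model notation, $\{\kappa\mid o(\kappa)\geq\kappa^{++}+\delta\}$ is stationary for every $\delta$. The main result, Theorem~\ref{main}, is that $(\star)$ is equiconsistent with $\gch+\HH$, and that so is the failure of Galvin's property at all successors of singulars. This is strictly below a $(\kappa+3)$-strong cardinal (Proposition~\ref{weaker}).

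The same theorem gives the exact strength of ``$\gch$ fails everywhere''. That statement was proved consistent by Foreman and Woodin \cite{FW}, and Woodin later obtained $2^\mu=\mu^{++}$ for all $\mu$; see Merimovich \cite{Mer}. Those proofs use Radin forcing on a single large cardinal, which $\HH$ does not provide.

\smallskip

The argument has four parts. In \S\ref{sec:AS} we recall the Abraham--Shelah poset and study its products. This already answers the question on consecutive failures, with no large cardinals (Theorem~\ref{consecutive}).

In \S\ref{sec:prep} we prepare the ground model and turn extenders into normal measures with guiding generics. We use Woodin's transfer and surgery arguments (see \cite{Cum}) and, as in \cite{BGGP}, Ben Shalom's idea of copying a Cohen generic \cite{BS}. The division of work between the preparation and the interleaved forcing is modelled on \cite{Mer}.

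In \S\ref{sec:limit} we develop a version of Magidor forcing \cite{Mag} in which forcings of the same kind are inserted between consecutive Magidor points. The idea of such insertions, as a substitute for a top measure, is due to Gitik and Jirattikansakul. They used it to add a club of former regulars from optimal assumptions \cite{GJ1}, sharpening \cite{Git}, and a club on which $\mathsf{SCH}$ fails \cite{GJ2}. Their forcings do not affect the cardinals outside the club. We must collapse between the points of the club and keep the $\kappa^+$-chain condition at each limit point $\kappa$. For this we present the forcing as an inverse limit of Boolean algebras.

In \S\ref{sec:strength} we assemble these set forcings into a model of $\zfc$, and derive the lower bound from a theorem of Gitik and Mitchell \cite{GM}.

\subsection{Notation}
Since we work with Boolean algebras, $q\leq p$ means that $q$ is stronger; this is opposite to \cite{BGGP}. Posets have a largest element. A poset is $\mu$-closed if decreasing sequences of length ${<}\mu$ have lower bounds, and a Boolean homomorphism is $\mu$-complete if it preserves meets of ${<}\mu$ elements. In the phrase ``adds no $\mu$-sequences'' we mean sequences of ordinals. For a set of ordinals $X$, $\Add(\mu,X)$ consists of the partial functions $d\colon X\times\mu\to\mu$ of size ${<}\mu$, and $d_i$ is the $i$-th section of $d$. We identify a generic filter for this poset with its union.

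We use the following standard facts; see \cite{Cum}.
\begin{itemize}
\item \emph{Easton's lemma.} A $\mu^+$-closed poset of $V$ adds no $\mu$-sequences over a $\mu^+$-cc extension of $V$.
\item \emph{Term forcing.} Let $\bT$ be the poset of $\bP$-names for elements of $\dot\bQ$, ordered as forced by the trivial condition. Then $\bP\times\bT$ projects onto $\bP*\dot\bQ$, and $\bT$ is $\mu$-closed if $\dot\bQ$ is forced to be.
\item \emph{Transfer.} Suppose $k\colon M_0\to M$ has \emph{width $\mu$}, that is, every element of $M$ has the form $k(f)(a)$ with $|\dom f|\leq\mu$ in $M_0$. If $H$ is $M_0$-generic for a poset adding no $\mu$-sequences, then $k[H]$ generates an $M$-generic filter. Lifts of $k$ to generic extensions still have width $\mu$.
\end{itemize}

\section{Consecutive failures of Galvin's property}\label{sec:AS}

\subsection{The Abraham--Shelah poset}

\begin{definition}
A sequence $\langle C_i\mid i\in X\rangle$ of clubs of a regular uncountable $\lambda$ is \emph{bad} if every club of $\lambda$ is included in $C_i$ for fewer than $\lambda$ many $i$.
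\end{definition}

Galvin's property fails at $\lambda$ exactly when there is a bad sequence of length $\lambda^+$. Badness passes to inner models containing the sequence. It is preserved when no subsets of $\lambda$ are added. It is also preserved by $\lambda$-cc forcing, since every new club then contains an old one (compare \cite[Lemma~2.1]{BGP}).

The next definition and lemma are due to Abraham and Shelah \cite[\S1]{AS}. We include a proof because we need the lemma under local arithmetic assumptions only.

\begin{definition}
Let $\mu^{<\mu}=\mu$. A \emph{thin name} is a nice $\Add(\mu,1)$-name for a closed bounded subset of $\mu^+$ into which no condition forces $\mu$ many ordinals. For a set of ordinals $X$, the poset $\bS(\mu,X)$ consists of the pairs $(d,R)$ where $d\in\Add(\mu,X)$ and $R$ maps a subset of $X$ of size ${\leq}\mu$ to thin names. We let $(d',R')\leq(d,R)$ if $d'\supseteq d$, $\dom R'\supseteq\dom R$, and $d'_i$ forces that $R'(i)$ end-extends $R(i)$ for all $i\in\dom R$.
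\end{definition}

Models with the same $\mu$-sequences compute the same poset, and $\bS(\mu,Y)$ is a factor of $\bS(\mu,X)$ for $Y\subseteq X$. A generic $g$ induces a generic $c$ for $\Add(\mu,X)$, its \emph{Cohen part}. It also yields the clubs $C_i=\bigcup\{R(i)^{c_i}\mid (d,R)\in g\}$.

\begin{lemma}\label{AS}
Let $\mu^{<\mu}=\mu$ and let $g$, $c$, $C_i$ be as above.
\begin{enumerate}
\item $\bS(\mu,X)$ is $\mu$-closed. If $2^\mu=\mu^+$, then every finite product of posets $\bS(\mu',X')$ with $\mu'\leq\mu$ is $\mu^{++}$-cc.
\item Every $\mu$-sequence of ordinals in $V[g]$ lies in $V[c]$. In particular, $\mu^+$ remains regular.
\item $\langle C_i\mid i\in X\rangle$ is bad in $V[g]$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The chain condition follows from the $\Delta$-system lemma, as there are at most $2^\mu$ thin names. Given a decreasing sequence of fewer than $\mu$ conditions $(d^\gamma,R_\gamma)$, put $d=\bigcup_\gamma d^\gamma$. Let $R(i)$ name the closure of $\bigcup_\gamma R_\gamma(i)$ if $d_i$ is in the generic, and $\emptyset$ otherwise. Suppose that $t$ forces $\mu$ many ordinals into $R(i)$. We may assume that $t\supseteq d_i$ and that $t$ decides every $\max R_\gamma(i)$. Then $\mu$ many of these ordinals lie below a single such maximum, so $t$ forces them into $R_\gamma(i)$, which is impossible. Hence $(d,R)$ is a condition and a lower bound.

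(2) Let $(d,R_0)$ force $\dot f\colon\mu\to\mathrm{Ord}$. For $\gamma<\mu$ we build $R_\gamma$, $d^\gamma$ and increasing ordinals $\delta_\gamma<\mu^+$. The conditions $(\emptyset,R_\gamma)$ will decrease, and $\delta_\gamma$ is chosen so that each $R_\gamma(i)$ is forced to be a subset of $\delta_\gamma$. At limits we proceed as in (1).

At stage $\gamma$ a bookkeeping device provides $\xi<\mu$, $d'\supseteq d$ and $Y_\gamma\in[X]^{<\mu}$. Obtain $R'$ by appending the point $\delta_\gamma$ to every $R_\gamma(i)$. Choose $(d^\gamma,R'')\leq(d',R')$ deciding $\dot f(\xi)$, with $Y_\gamma\times\gamma\subseteq\dom d^\gamma$. For $i\in\dom R''$, let $R_{\gamma+1}(i)$ name $R''(i)$ if $d^\gamma_i$ is in the generic, and $R_\gamma(i)$ otherwise (read $\emptyset$ if this is undefined). These names are thin, and $(d^\gamma,R_{\gamma+1})$ decides $\dot f(\xi)$.

The set $Y$ of all coordinates mentioned in the construction has size ${\leq}\mu$. So we can arrange that every pair $(\xi,d')$ with $d\subseteq d'\in\Add(\mu,Y)$ is treated, and that every $i\in Y$ lies in $Y_\gamma$ for all large $\gamma$.

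Let $R^*(i)$ name the closure of $\bigcup_{\gamma<\mu}R_\gamma(i)$. To see that it is thin, suppose that $t$ forces a set $x$ of order type $\mu$ into it. For all large $\gamma$ it is forced that $R^*(i)\cap\delta_\gamma=R_\gamma(i)$, so $x$ is cofinal in $\sup_\gamma\delta_\gamma$. Pick $\zeta\in\mu\setminus\dom t$ and $\gamma_0>\zeta$ such that $i\in Y_\gamma\cap\dom R_\gamma$ for all $\gamma\geq\gamma_0$. Pick $\gamma_1$ with $x\cap[\delta_{\gamma_0},\delta_{\gamma_1})\neq\emptyset$. Extend $t$ at $\zeta$ so that it becomes incompatible with $d^\gamma_i$ for all $\gamma\in[\gamma_0,\gamma_1)$. The extension forces $R^*(i)\cap\delta_{\gamma_1}=R_{\gamma_0}(i)\subseteq\delta_{\gamma_0}$, a contradiction.

Finally, let $d''\supseteq d$ and $\xi<\mu$. The pair $(\xi,d''\rest(Y\times\mu))$ was treated at some stage $\gamma$, and $(d^\gamma\cup d'',R^*)$ decides $\dot f(\xi)$. Thus $(d,R^*)$ forces $\dot f\in V[c]$.

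(3) Let $x$ consist of the first $\mu$ points of a club. By (2), $x\in V[c\rest Y]$ for some $Y\in V$ of size ${\leq}\mu$. Suppose $x\subseteq C_i$ with $i\notin Y$. Then $x\subseteq R(i)^{c_i}$ for some thin name $R(i)$. Since $c_i$ is generic over $V[c\rest Y]$, a single condition forces all of $x$ into $R(i)$, which is impossible.
\end{proof}

\subsection{Products}

\begin{lemma}\label{sandwich}
Let $\mu^{<\mu}=\mu$. Suppose that $\bQ$ adds no $\mu$-sequences and that $\bL$ is $\mu^+$-cc in the extension by $\bQ\times\bS(\mu,X)$. Then after forcing with $\bQ\times\bS(\mu,X)\times\bL$, the cardinal $\mu^+$ is regular, $\langle C_i\mid i\in X\rangle$ is bad, and every $\mu$-sequence of ordinals lies in the extension by $\Add(\mu,X)\times\bL$.
\end{lemma}

\begin{proof}
Forcing with $\bQ$ does not change $\bS(\mu,X)$, so Lemma~\ref{AS} applies in $V^\bQ$. Then $\bL$ preserves regularity and badness. A nice $\bL$-name for a $\mu$-sequence is coded by a $\mu$-sequence, so it is added over $V^\bQ$ by $\Add(\mu,X)$. A nice $\Add(\mu,X)$-name for that code is again coded by a $\mu$-sequence, so it lies in $V$.
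\end{proof}

\begin{theorem}\label{consecutive}
Assume $\gch$. The Easton product of the posets $\bS(\mu,\mu^{++})$, for $\mu$ regular, forces that Galvin's property fails at the successor of every regular cardinal. In particular, $\Gal{\aleph_{n+1}}{\aleph_{n+2}}$ fails for all $n<\omega$.
\end{theorem}

\begin{proof}
Fix a regular $\mu$ and write a long initial segment of the product as $\bL\times\bS(\mu,\mu^{++})\times\bQ$, with $\bQ$ $\mu^+$-closed. Either $|\bL|\leq\mu$, or $\mu=\sigma^+$ with $\sigma$ regular and $\bL$ is the product of $\bS(\sigma,\mu^+)$ with a poset of size ${\leq}\mu$. The other two factors are $\mu$-closed and preserve $\mu^+$, so by Lemma~\ref{AS}(1) $\bL$ is $\mu^+$-cc after forcing with them. As in Easton's theorem, $\zfc$ is preserved. By Lemma~\ref{sandwich}, $\mu^+$ stays regular and carries a bad sequence of length $\mu^{++}$. The same argument at $\mu^+$ shows that $\mu^{++}$ is preserved.
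\end{proof}

\section{The preparation}\label{sec:prep}

From here to the end of \S\ref{sec:upper}, $V$ satisfies $\gch+\HH$. Let $\bP$ be the Easton-support iteration of length $\mathrm{Ord}$ which at each inaccessible $\alpha$ forces with
\[\bS(\alpha,\alpha^{++})\times\bS(\alpha^+,\alpha^{+3})\times\bS(\alpha^{++},\alpha^{+4}).\]
Let $G$ be generic and $W=V[G]$. As usual for reverse Easton iterations, $W$ satisfies $\zfc$ in the language with a predicate for $V$, and it has the same inaccessibles as $V$. Definability in $W$ always allows this predicate and parameters. If $\alpha$ is inaccessible, then $V[G_\alpha]$ satisfies $\alpha^{<\alpha}=\alpha$, and from $\alpha$ on it has the cardinals of $V$ and satisfies $\gch$. For such $\alpha$, the notation $\alpha^{+n}$ refers to $V$.

\subsection{The interval forcing}
For inaccessibles $\alpha<\beta$ we make three definitions \emph{in $V$}.
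\begin{itemize}
\item $\mathcal C_\alpha$ is the class of $\alpha^{+3}$-closed posets.
\item $\bI(\alpha,\beta)=\Col(\alpha^{+4},\beta)\times\bS(\alpha^{+3},\beta^+)$.
\item $\bJ(\alpha,\beta)$ is the product, with supports of size ${\leq}\alpha^{++}$, of all posets in $\mathcal C_\alpha\cap V_\beta$ and all $\bI(\alpha',\beta)$ with $\alpha'\in[\alpha,\beta)$ inaccessible.
\end{itemize}
Both posets belong to $\mathcal C_\alpha$ and have size $\beta^+$. By the $\Delta$-system lemma they are $\beta^+$-cc in every extension in which $\beta$ is inaccessible and $\beta^+$ is preserved.

\begin{lemma}\label{interval}
Let $\alpha<\beta$ be inaccessible.
\begin{enumerate}
\item No poset in $\mathcal C_\alpha$ adds $\alpha^{++}$-sequences to $W$.
\item Every $\alpha$-sequence of ordinals in $W$ lies in $V[G_\alpha][c]$, where $c$ is the Cohen part of the generic for $\bS(\alpha,\alpha^{++})$. Also, $W\models 2^\alpha=\alpha^{++}$.
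\item After forcing with $\bI(\alpha,\beta)$ over $W$, the first five cardinals above $\alpha$ are $\alpha^+,\dots,\alpha^{+4},\beta^+$. Galvin's property fails at the first four, and $2^\lambda\leq\lambda^{++}$ holds for the first three.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\bQ\in\mathcal C_\alpha$ and let $K\subseteq\bQ$ be generic over $W$. Every set in $W[K]$ lies in some $V[G_\theta][K]$. This model is contained in an extension of $V[G_{\alpha+1}]$ by $\bT\times\bQ$, where $\bT\in V$ is the term forcing for $\bP_\theta/\bP_{\alpha+1}$. Note that $\bT$ is $\alpha^{+4}$-closed. Regularity, badness and the absence of new sequences pass to inner models, so we may verify them in this larger extension.

By Easton's lemma, $\bT\times\bQ$ adds no $\alpha^{++}$-sequences to $V[G_\alpha]$. For $n\leq2$ apply Lemma~\ref{sandwich} over $V[G_\alpha]$ with $\mu=\alpha^{+n}$ and the three factors
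\[\bT\times\bQ\times\!\!\prod_{n<m\leq2}\!\!\bS(\alpha^{+m},\alpha^{+m+2}),\qquad \bS(\mu,\mu^{++}),\qquad \bL=\prod_{m<n}\bS(\alpha^{+m},\alpha^{+m+2}).\]
The hypotheses hold by Lemma~\ref{AS}. So $\alpha^{+n+1}$ is regular in $W[K]$ and carries a bad sequence of length $\alpha^{+n+2}$. Moreover, all $\mu$-sequences of $W[K]$ are added to $V[G_\alpha]$ by $\Add(\mu,\mu^{++})\times\bL$. This poset is $\mu^+$-cc of size $\mu^{++}$, so $2^\mu\leq\alpha^{+n+2}$ in $W[K]$. The cases $n=2$ and $n=0$ give (1) and (2).

Now let $\bQ=\bI(\alpha,\beta)$. Apply Lemma~\ref{sandwich} over $V$ with $\mu=\alpha^{+3}$ and the factors $\bT\times\Col(\mu^+,\beta)$, $\bS(\mu,\beta^+)$ and $\bP_{\alpha+1}$. The first two add no $\alpha^{++}$-sequences and preserve $\mu^+$, so $\bP_{\alpha+1}$ remains $\mu^+$-cc by Lemma~\ref{AS}(1). Thus $\alpha^{+4}$ is regular in $W[K]$ and carries a bad sequence of length $\beta^+$. Counting $\Add(\mu,\beta^+)\times\bP_{\alpha+1}$-names gives $2^\mu\leq\beta^+$. Finally, $K$ collapses $\beta$ to $\alpha^{+4}$ and preserves $\beta^+$ by the chain condition.
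\end{proof}

\subsection{Guided measures}

\begin{definition}
In $W$, a \emph{guided measure} on $\nu$ is a pair $(U,F)$ such that $U$ is a normal measure on $\nu$ and, for the ultrapower $j\colon W\to N$,
\begin{enumerate}
\item $j(V)$ and $V$ have the same $H(\nu^{++})$;
\item $F$ is an $N$-generic filter on $\bJ(\nu,j(\nu))^{j(V)}$.
\end{enumerate}
A \emph{guided chain} on $\nu$ is a sequence $\langle(U_\xi,F_\xi)\mid\xi<\ell\rangle$ of guided measures on $\nu$, with $\ell<\nu$, such that $(U_\xi,F_\xi)\in\Ult(W,U_\eta)$ whenever $\xi<\eta<\ell$.
\end{definition}

\begin{lemma}\label{absolute}
Given a guided chain on $\nu$, let $j_\xi\colon W\to N_\xi$ be the ultrapowers, and let $\eta<\ell$. For $\xi<\eta$, the ultrapower map of $N_\eta$ by $U_\xi$ is $j_\xi\rest N_\eta$. Moreover, the first $\eta$ terms form a guided chain in the sense of $(N_\eta,j_\eta(V))$.
\end{lemma}

\begin{proof}
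The model $N_\eta$ is closed under $\nu$-sequences. This gives the first assertion, and shows that the sequence of the first $\eta$ terms lies in $N_\eta$. By clause (1), $V$ and $j_\eta(V)$ have the same $V_\nu$ and the same posets $\bJ(\alpha,\nu)$. Applying $j_\xi$, we see that $N_\eta$ computes the objects in clauses (1) and (2) for $U_\xi$ correctly. Genericity passes from $N_\xi$ to its submodel $j_\xi(N_\eta)$. Finally, these two models agree below rank $j_\xi(\nu)$. For $\zeta<\xi$ the pair $(U_\zeta,F_\zeta)$ has smaller rank, because $U_\zeta\in N_\xi$ and $j_\xi(\nu)$ is inaccessible there. So the pair lies in $j_\xi(N_\eta)$.
\end{proof}

\begin{lemma}\label{lifting}
Suppose that in $V$ the cardinal $\kappa$ carries a Mitchell increasing sequence of strong extenders of length $\delta<\kappa$. Then in $W$ it carries a guided chain of length $\delta$.
\end{lemma}

\begin{proof}
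We attach a guided measure to each strong extender $E$ on $\kappa$, and then check that the Mitchell order is respected. Let $g^0\times g^1\times g^2$ be the generic at stage $\kappa$, with Cohen parts $c^0,c^1,c^2$.

Let $j\colon V\to M$ be the ultrapower by $E$. Let $j_0\colon V\to M_0$ be the ultrapower by the derived normal measure, and $k\colon M_0\to M$ the factor map. Both models are closed under $\kappa$-sequences, and $k$ has width $\mu=(\kappa^{++})^{M_0}$. Put $\theta=(\kappa^{+4})^M$. By $\gch$ we have $|j_0(\kappa^+)|=\kappa^+$ and $\theta<j(\kappa)<\kappa^{+3}$.

\begin{claim}
In $W$ there is an $M$-generic filter $F\times(\hat G*c^*)$ for
\[\bJ(\kappa,j(\kappa))^M\times j(\bP_\kappa*\Add(\kappa,\kappa^+))\]
such that $\hat G$ begins with $G_\kappa*(g^0\times h^1\times h^2)$ for some $h^1,h^2$.
\end{claim}

\begin{proof}[Proof of claim]
In $M_0$, let $\bT$ be the term forcing for the part of $j_0(\bP_\kappa*\Add(\kappa,\kappa^+))$ after stage $\kappa$. There $\bT\times\bJ(\kappa,j_0(\kappa))$ is $\kappa^{+3}$-closed, has size $j_0(\kappa^+)$, and is $j_0(\kappa^+)$-cc by the $\Delta$-system lemma. Seen from $V$, it is $\kappa^+$-closed and has only $\kappa^+$ maximal antichains lying in $M_0$. So there is an $M_0$-generic $Z_0\in V$ for it. Transfer $Z_0$ to an $M$-generic $Z\in V$, and lift $k$ to
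\[k\colon\bar M_0=M_0[Z_0][G_\kappa]\longrightarrow\bar M=M[Z][G_\kappa].\]
By Easton's lemma, $\bar M$ and $M[G_\kappa]$ compute the same forcing at stage $\kappa$, and likewise for $\bar M_0$. Since $H(\kappa^{++})^{V[G_\kappa]}\subseteq M[G_\kappa]$, the following holds for $\bar M$ and for $M[G_\kappa]$:
\begin{itemize}
\item[$(\dagger)$] if $X$ has size ${\leq}\kappa^{++}$ in the model, then every subset of $X$ of size ${\leq}\kappa^+$ in $V[G_\kappa]$ belongs to the model.
\end{itemize}
For such sets $X$ of ordinals, $\bar M$ therefore computes $\Add(\kappa^{++},X)$, $\bS(\kappa^+,X)$ and $\bS(\kappa,X)$ as $V[G_\kappa]$ does. We now find generics for the three factors at stage $\kappa$.

$\blacktriangleright$ \emph{The factor $\bS(\kappa^{++},\theta)$.} Its preimage $\bS(\mu,\mu^{++})^{M_0[G_\kappa]}$ is $\kappa^+$-closed in $V[G_\kappa]$. Counting nice names, it has at most $|j_0(\kappa^+)|=\kappa^+$ dense subsets in $\bar M_0$. Choose an $\bar M_0$-generic $h_0\in V[G_\kappa]$, with Cohen part $c_0$. The union $m$ of the $k$-images of the conditions in $c_0$ is a function of size ${\leq}\kappa^+$. Let $c$ be $c^2\rest\theta$ overwritten by $m$; it is still generic over $V[G_\kappa]$.

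A maximal antichain of $\Add(\kappa^{++},\theta)^{\bar M}$ in $\bar M$ is supported on a set $X$ as in $(\dagger)$, so $c$ meets it. Hence $c$ is $\bar M$-generic, and $k$ lifts to $\bar M_0[c_0]\to\bar M[c]$. By Lemma~\ref{AS}(2), the quotient leading from $c_0$ to $h_0$ adds no $\mu$-sequences. Transferring its generic gives an $\bar M$-generic $h^2\in V[G_\kappa][g^2]$ with Cohen part $c$.

$\blacktriangleright$ \emph{The factor $\bS(\kappa^+,\theta')$, where $\theta'=(\kappa^{+3})^M$.} Let $h^1=\bigcup_{\gamma<\theta'}g^1\rest\gamma$. By Lemma~\ref{AS}, in $\bar M[h^2]$ the cardinal $\theta'$ is regular and the poset is $\theta'$-cc. So each maximal antichain there lies in some $\bS(\kappa^+,\gamma)$ with $\gamma<\theta'$. By $(\dagger)$ and the genericity of $g^1$ over $V[G_\kappa][g^2]$, it is met by $h^1$.

$\blacktriangleright$ \emph{The factor $\bS(\kappa,\kappa^{++})$.} By $(\dagger)$, $g^0$ is generic for it over $\bar M[h^2][h^1]$.

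Thus $G_\kappa*(g^0\times h^1\times h^2)$ is generic over $M[Z]$. Use it to evaluate the terms in the first component of $Z$; this gives $\hat G*c^*$. Let $F$ be the second component of $Z$.
\end{proof}

\begin{claim}
There is $\hat c\in W$ such that $F\times(\hat G*\hat c)$ is $M$-generic for
\[\bJ(\kappa,j(\kappa))^M\times j(\bP_\kappa*\Add(\kappa,\kappa^{++})),\]
and $\hat c(j(\gamma),\xi)=c^0(\gamma,\xi)$ and $\hat c(j(\gamma),\kappa)=\gamma$ for all $\gamma<\kappa^{++}$ and $\xi<\kappa$.
\end{claim}

\begin{proof}[Proof of claim]
Fix a sequence $\vec\sigma=\langle\sigma_\gamma\mid\gamma<\kappa^{++}\rangle\in M$ of injections $\sigma_\gamma\colon\gamma\to\kappa^+$. For $x<j(\kappa^{++})=\sup j[\kappa^{++}]$, let $\gamma_x$ be least with $x<j(\gamma_x)$, and let $\varphi(x)<j(\kappa^+)$ code the pair $(\gamma_x,j(\sigma_{\gamma_x})(x))$. Then $\varphi$ is injective.

Let $Y\in[\kappa^{++}]^{\leq\kappa}\cap V$. If $x\in j(Y)$, then $\gamma_x=\sup\{y+1\mid y\in Y\cap\gamma_x\}$ by minimality. So $\gamma_x$ takes at most $\kappa$ values on $j(Y)$. As $M$ is closed under $\kappa$-sequences, $\varphi\rest j(Y)\in M$.

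Define $\hat c$ on $j[\kappa^{++}]\times(\kappa+1)$ as the claim requires, and put $\hat c(x,\xi)=c^*(\varphi(x),\xi)$ elsewhere. For $Y$ as above, $\hat c\rest j(Y)$ arises from $c^*$ in two steps: copying along a map in $M$, and overwriting by a condition of $M[\hat G]$ with domain $j[Y]\times(\kappa+1)$. So $\hat c\rest j(Y)$ is generic over $M[F][\hat G]$.

The displayed poset is $j(\kappa^+)$-cc in $M$, by the $\Delta$-system lemma. So the Cohen coordinates mentioned in a maximal antichain form a set $j(f)(a)$, where $|\dom f|\leq\kappa$ and the values of $f$ have size ${\leq}\kappa$. This set is included in $j(Y)$, where $Y$ is the union of those values. Hence the antichain is met.
\end{proof}

Now $j$ lifts to $\hat\jmath\colon V[G_\kappa][c^0]\to M[\hat G][\hat c]$. By Lemma~\ref{interval}(2), the domain of $\hat\jmath$ is closed under $\kappa$-sequences in $W$. So $U=\{X\subseteq\kappa\mid\kappa\in\hat\jmath(X)\}$ is a normal measure in $W$; let $j_U\colon W\to N$ be its ultrapower. Each $\gamma<\kappa^{++}$ equals $\hat\jmath(c^0_\gamma)(\kappa)$, so every element of $M[\hat G][\hat c]$ has the form $\hat\jmath(f)(\kappa)$. Hence $j_U$ extends $\hat\jmath$, and $j_U(V)=M$. By elementarity, $M[\hat G][\hat c]$ is closed under $j(\kappa)$-sequences in $N$, and $\bJ(\kappa,j(\kappa))^M$ is $j(\kappa^+)$-cc in $N$. So $F$ is $N$-generic, and $(U,F)$ is a guided measure.

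\begin{claim}
Let $E'$ be another strong extender on $\kappa$, and denote the objects attached to it by primes. If $E\in M'$, then $(U,F)\in N'$.
\end{claim}

\begin{proof}[Proof of claim]
Only the restrictions of $j$ and $j_0$ to $H(\kappa^{++})^V$, and the corresponding part of $k$, enter the definition of $(U,F)$. So this pair is computed, with no further choices, from
\[H(\kappa^{++})^V,\quad E,\quad\vec\sigma,\quad Z_0,\quad h_0,\quad G_\kappa,\quad g^0,\quad g^1\rest\theta,\quad c^2\rest\theta.\]
We check that all of these lie in $M'[\hat G']\subseteq N'$. This is clear for the first two and for $G_\kappa$ and $g^0$. The sets $Z_0$ and $h_0$ belong to $H(\kappa^{++})^{V[G_\kappa]}$. From $E$ the model $M'$ computes $j(V_\kappa)$, which contains $\vec\sigma$, and it sees that $|\theta|=\kappa^{++}$. Thus $\theta<(\kappa^{+3})^{M'}$, and $g^1\rest\theta=(h^1)'\rest\theta$. Finally, $c^2\rest\theta$ differs from $c'\rest\theta$ only on $\dom m'$. The original values of $c^2\rest\theta$ there form a set of size ${\leq}\kappa^+$ in $V[G_\kappa]$, and this set lies in $M'[G_\kappa]$ by $(\dagger)$.
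\end{proof}

Applying the construction to each extender of the sequence proves the lemma.
\end{proof}

\begin{corollary}\label{reflect}
In $W$, for every definable $f\colon\mathrm{Ord}\to\mathrm{Ord}$ and every $\delta$, some $\kappa>\delta$ is closed under $f$ and carries a guided chain of length $\delta$.
\end{corollary}

\begin{proof}
Let $p\in G$ force that the definition gives a function. In $V$ there is a definable club of $\kappa$ with the following property: $p\in V_\kappa$, and for all $\gamma<\kappa$, each $q\leq p$ in $V_\kappa$ has an extension in $V_\kappa$ forcing $f(\gamma)<\kappa$. Apply $\HH$ to this club. The resulting $\kappa$ is inaccessible, so $\bP\cap V_\kappa=\bP_\kappa$, and $\kappa$ is closed under $f$ by the genericity of $G_\kappa$. Now use Lemma~\ref{lifting}.
\end{proof}

\section{A Magidor-type forcing for the failure of Galvin's property}\label{sec:limit}

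Throughout this section we work in $W$.

\subsection{Segments and morphisms}
Let $\Phi(\alpha)$ be the statement: Galvin's property fails at every regular uncountable $\lambda\leq\alpha$, and $2^\lambda\leq\lambda^{++}$ for every infinite cardinal $\lambda\leq\alpha$. It persists to outer models with the same subsets of $\alpha^{++}$.

\begin{definition}
A \emph{segment} is a nontrivial complete Boolean algebra $\bA$ together with an inaccessible $\alpha$, its \emph{top}, such that $\bA$ is $\alpha^+$-cc, has size ${\leq}\alpha^{++}$, and forces $\Phi(\alpha)$.
\end{definition}

The first two requirements already force $2^\lambda\leq\lambda^{++}$ for $\lambda=|\alpha|$, by Lemma~\ref{interval}(2). If $\bA$ is a segment and $a\neq0$, then $\bA\rest a$ is a segment with the same top. A product of at most $\alpha$ many algebras that are segments with top $\alpha$ is again such a segment; as a forcing, it is their lottery sum.

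The next notion plays the role of the Prikry property.

\begin{definition}
Let $\bA$ be a segment with top $\alpha$, and let $e\colon\bA\to\bB$ be a complete homomorphism, not necessarily injective, into a complete Boolean algebra. A \emph{retraction of $e$ at $b\in\bB$} is a triple $(a,\bQ,\dot r)$ such that $0\neq a\in\bA$, $\bQ\in\mathcal C_\alpha$, and $\bQ$ forces over $W$ that $\dot r\colon\bB\to\bA\rest a$ is an $\alpha^{+3}$-complete homomorphism with
\[\dot r(b)=a\qquad\text{and}\qquad\dot r(e(x))=x\wedge a\quad\text{for all }x\in\bA.\]
We call $e$ \emph{tame} if it has a retraction at every $b\neq0$. A \emph{morphism} is a tame map into a segment whose top is at least $\alpha$.
\end{definition}

For $b\neq0$ we write $e^b\colon\bA\to\bB\rest b$ for the map $x\mapsto e(x)\wedge b$. For an inaccessible $\beta>\alpha$, let $\bA[\beta]$ be the regular open algebra of the forcing product of $\bA$ and $\bI(\alpha,\beta)$. We regard $\bA$ as a complete subalgebra of it.

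\begin{lemma}\label{tame}
Let $\bA$, $\alpha$ and $e\colon\bA\to\bB$ be as in the definition.
\begin{enumerate}
\item If $e$ is tame and $H\subseteq\bB$ is generic, then $W[H]$ and $W[e^{-1}[H]]$ have the same subsets of $\alpha^{++}$. In particular, $\bB$ forces $\Phi(\alpha)$.
\item If $e$ is a morphism and $f\colon\bB\to\mathbb C$ is tame, then $f\circ e$ is tame.
\item Suppose that for each $b\neq0$ there is an $\alpha^{+3}$-complete homomorphism $p$ on $\bB$ such that $p(b)\neq0$ and $p\circ e$ is tame. Then $e$ is tame.
\item The identity is tame. If $e$ is tame and $0\neq b\leq e(a)$, then the restriction of $e^b$ to $\bA\rest a$ is tame.
\item $\bA[\beta]$ is a segment with top $\beta$, and the inclusion $\bA\to\bA[\beta]$ is a morphism. If $K\subseteq\bI(\alpha,\beta)$ is generic, then
\[r_K(y)=\bigvee\{x\in\bA\mid\exists q\in K\ (x,q)\leq y\}\]
defines a homomorphism $\bA[\beta]\to\bA$ which is the identity on $\bA$ and preserves the meets of all families in $W$.
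\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\dot x$ name a subset of $\alpha^{++}$, put $b_\gamma=\|\gamma\in\dot x\|$, and let $b\neq0$. Take a retraction $(a,\bQ,\dot r)$ at $b$ and force with $\bQ$. By Lemma~\ref{interval}(1), the sequence of the elements $a_\gamma=r(b_\gamma)$ lies in $W$. Put
\[b'=b\wedge\bigwedge_{\gamma<\alpha^{++}}(b_\gamma\leftrightarrow e(a_\gamma)).\]
Then $r(b')=a$, so $b'\neq0$. And $b'$ forces $\dot x=\{\gamma\mid a_\gamma\in e^{-1}[\dot H]\}$.

(2) Given $c\neq0$, take a retraction $(b,\bQ_1,\dot r_1)$ of $f$ at $c$ and a retraction $(a,\bQ_0,\dot r_0)$ of $e$ at $b$. The product $\bQ_0\times\bQ_1$ is in $\mathcal C_\alpha$, so it adds no $\alpha^{++}$-sequences. Hence it forces $\dot r_0\circ\dot r_1$ to be $\alpha^{+3}$-complete, and this gives a retraction of $f\circ e$ at $c$.

(3) If $(a,\bQ,\dot r)$ is a retraction of $p\circ e$ at $p(b)$, then $(a,\bQ,\dot r\circ p)$ is a retraction of $e$ at $b$.

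(4) For the identity, use the trivial poset and $x\mapsto x\wedge b$. For the second assertion, let $(a',\bQ,\dot r)$ be a retraction of $e$ at some $b'\leq b$. Then $a'=r(b')\leq r(e(a))\leq a$, and we restrict $\dot r$ to $\bB\rest b$.

(5) By Lemma~\ref{interval}(1), $K$ adds no subsets of $\bA$, so $\bA$ is complete and $\alpha^+$-cc in $W[K]$. There $r_K(y)$ is the Boolean value of the statement that $y$ lies in the filter generated by $\dot H\times K$. That filter is $W$-generic, which gives the stated properties of $r_K$. If $(a,q)\leq b$, then $a$, the cone below $q$ and $y\mapsto a\wedge r_{\dot K}(y)$ form a retraction at $b$.

The algebra $\bA[\beta]$ is $\beta^+$-cc and has size at most $(\beta^+)^\beta=\beta^{++}$. By (1) it forces $\Phi(\alpha)$. Forcing with $\bA$ over $W[K]$ preserves the cardinals $\lambda>\alpha$, the values $2^\lambda$, and bad sequences on such $\lambda$. So $\Phi(\beta)$ follows from Lemma~\ref{interval}(3).
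\end{proof}

\subsection{Meeting many dense classes}
A class $D$ of morphisms with domain $\bA$ is \emph{open} if $e\in D$ implies $f\circ e\in D$ for every morphism $f$ composable with $e$. It is \emph{dense} if for every morphism $e$ with domain $\bA$ there is a morphism $f$ with $f\circ e\in D$. We say that $e$ is \emph{locally in $D$} if $\bigvee\{b\mid e^b\in D\}=1$. For open $D$, this property passes from $e$ to $f\circ e$, by Lemma~\ref{tame}(4).

\begin{theorem}\label{limit}
Let $\bA$ be a segment with top $\rho$, and let $\langle D_\xi\mid\xi<\rho\rangle$ be a definable sequence of dense open classes of morphisms with domain $\bA$. Then some morphism is locally in every $D_\xi$.
\end{theorem}

We shall add a Magidor sequence of length $\rho$ and meet $D_\xi$ right after its $\xi$-th point. The presentation is suggested by Prikry forcing. There a Boolean value is determined by the set of stems that directly force it, and a stem is in this set if and only if almost all of its one-point extensions are. We take such coherent families as the definition of the algebra.

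\begin{proof}
Let $e\colon\bA\to\bL$ be a morphism and $\xi<\rho$. A \emph{move} for $(e,\xi)$ consists of:
\begin{itemize}
\item a segment $\bL^+\supseteq\bL$ such that the inclusion is a morphism and $e$, as a map into $\bL^+$, is locally in $D_\xi$;
\item retractions $(a_i,\bQ_i,\dot r_i)$, $i\in I$, of this inclusion, such that the $a_i$ form a maximal antichain of $\bL$.
\end{itemize}

\begin{claim}
Every pair $(e,\xi)$ has a move.
\end{claim}

\begin{proof}[Proof of claim]
Let $0\neq x\in\bL$. By density there is a morphism $f$ on $\bL\rest x$ with $f\circ e^x\in D_\xi$. As $f$ is complete, there is a least $y\leq x$ with $f(y)=1$, and $f$ is an injective morphism on $\bL\rest y$. So there are a maximal antichain $Y\subseteq\bL$ and injective morphisms $f_y\colon\bL\rest y\to\bB_y$ with $f_y\circ e^y\in D_\xi$ for $y\in Y$.

Take an inaccessible $\beta$ above the tops of all $\bB_y$, and let $\bL^+=\prod_{y\in Y}\bB_y[\beta]$. By Lemma~\ref{tame}, $x\mapsto\langle f_y(x\wedge y)\mid y\in Y\rangle$ is an injective morphism. Identify $\bL$ with its image. A retraction $(a,\bQ,\dot r)$ at an element $x$ of $\bL$ has $a\leq x$. So the possible first coordinates are dense in $\bL$, and we choose a maximal antichain of them.
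\end{proof}

By Corollary~\ref{reflect}, fix $\kappa$ carrying a guided chain of length $\rho$, such that $\bA,\rho\in W_\kappa$ and every pair $(e,\xi)\in W_\kappa$ has a move in $W_\kappa$. Let the function $\Sigma$ choose such moves.

A \emph{node} $u$ consists of an inaccessible $\nu_u\leq\kappa$ and a guided chain on $\nu_u$ of length $\ell_u\leq\rho$, possibly empty, where $\bA,\rho\in W_{\nu_u}$ and $W_{\nu_u}$ is closed under $\Sigma$. Shortening the chain to length $\eta$ gives a node $u\rest\eta$. We add a formal symbol $*$ with $\nu_*=\rho$, $\ell_*=-1$, $\bL_*^+=\bA$ and $e_*=\mathrm{id}$. For $w$ a node or $*$, write $w\prec u$ if $\nu_w<\nu_u$ and $\ell_w<\ell_u$.

By recursion on $(\nu_u,\ell_u)$, ordered lexicographically, we define a segment $\bL_u$ with top $\nu_u$. For each $w\prec u$ we also define a nonzero $a_{wu}\in\bL_u$ and a morphism $e_{wu}\colon\bL_w^+\to\bL_u\rest a_{wu}$. Writing $e_u=e_{*u}$, we shall have:
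\begin{itemize}
\item[(a)] for $-1\leq\xi<\ell_u$, the $a_{wu}$ with $\ell_w=\xi$ form a maximal antichain;
\item[(b)] $e_{wu}(e_w(x))=e_u(x)\wedge a_{wu}$ for all $x\in\bA$.
\end{itemize}
By (a), $e_u$ is a morphism $\bA\to\bL_u$. If $\nu_u<\kappa$ and $\ell_u<\rho$, we attach to $u$ the move $\Sigma(e_u,\ell_u)$ and call its segment $\bL_u^+$. The objects $\bL_u$ and $e_{wu}$ will have rank below the next inaccessible after $\nu_u$. So, by closure under $\Sigma$, everything attached to a node $w\prec u$ lies in $W_{\nu_u}$.

\smallskip

\emph{The algebra.} Fix a node $u$ with chain $\langle(U_\eta,F_\eta)\mid\eta<\ell\rangle$ on $\nu$. For $-1\leq\eta<\ell$ put
\[\bB_\eta=\prod\{\bL_v^+[\nu]\mid\nu_v<\nu,\ \ell_v=\eta\}.\]
For $0\leq\eta<\ell$ we define below a $\nu$-complete homomorphism $\pi_\eta\colon\bB_\eta\to\bL_{u\rest\eta}$, depending only on $u\rest(\eta+1)$. A \emph{thread} is a sequence $b\in\prod_{-1\leq\eta<\ell}\bB_\eta$ such that
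\[b\rest\eta=\pi_\eta(b_\eta)\qquad\text{whenever }0\leq\eta<\ell.\]
We let $\bL_u$ be the Boolean algebra of all threads, with the coordinatewise operations. In particular, the elements of $\bL_{u\rest\eta}$ are sequences indexed by $[-1,\eta)$, so the equation makes sense.

Let $w\prec u$, $\xi=\ell_w$ and $x\in\bL_w^+$. For $\xi\leq\eta<\ell$ define $x^\eta\in\bB_\eta$ by
\[x^\eta(v)=\begin{cases}x&\text{if }v=w,\\ e_{wv}(x)&\text{if }w\prec v,\\ 0&\text{otherwise.}\end{cases}\]
Here we use the inclusions $\bL_v\subseteq\bL_v^+\subseteq\bL_v^+[\nu]$. Put
\[e_{wu}(x)=\pi_\xi(x^\xi)^\frown\langle x^\eta\mid\xi\leq\eta<\ell\rangle\qquad\text{and}\qquad a_{wu}=e_{wu}(1),\]
where the first part is omitted if $\xi=-1$.

\smallskip

\emph{The maps $\pi_\eta$.} Let $j\colon W\to N$ be the ultrapower by $U_\eta$. Applying $j$ to the construction below $\nu$ gives the construction of $N$ below $j(\nu)$. By Lemma~\ref{absolute}, $u\rest\eta$ is one of its nodes. In particular, the index set of $\bB_\eta$ is nonempty, and $\bB_\eta$ is a segment with top $\nu$.

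We check in a moment that $N$ attaches to $u\rest\eta$ the true algebra $\bL=\bL_{u\rest\eta}$ and the true maps $e_{w,u\rest\eta}$. It also attaches a move, consisting of some $\bL^+$ with top $\alpha<j(\nu)$ and retractions $(a_i,\bQ_i,\dot r_i)$, $i\in I$. The posets $\bQ_i$ and $\bI(\alpha,j(\nu))^{j(V)}$ are factors of $\bJ(\nu,j(\nu))^{j(V)}$. So $F_\eta$ provides $N$-generic filters for all of them. Use these to evaluate each $\dot r_i$ to a map $r_i$, and to form the map $r_K\colon(\bL^+[j(\nu)])^N\to\bL^+$ of Lemma~\ref{tame}(5). Set
\[r(z)=\bigvee_{i\in I}r_i(r_K(z))\qquad\text{and}\qquad\pi_\eta(y)=r\bigl(j(y)(u\rest\eta)\bigr).\]
Since the $a_i$ form a maximal antichain, $r$ is a homomorphism into $\bL$ which is the identity on $\bL$. It preserves meets of ${<}\nu$ elements, because such families lie in $N$. As $\nu$ is the critical point of $j$, the map $\pi_\eta$ is $\nu$-complete.

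Here is the promised check. The construction below $\nu$ is the same in $N$ as in $W$, since each of its objects lies in $W_\nu$. The posets $\bI(\alpha',\nu)$ are the same, by clause (1) in the definition of a guided measure. By the $\nu^+$-cc and the closure of $N$ under $\nu$-sequences, the algebras $\bB_\xi$ are the same. For $\xi<\eta$, the formula for $\pi_\xi$ uses only $F_\xi$ and the ultrapower map by $U_\xi$, applied to objects common to $N$ and $W$. By Lemma~\ref{absolute}, $N$ obtains the same $\pi_\xi$. Hence it obtains the same threads and the same maps $e_{w,u\rest\eta}$.

\smallskip

It remains to verify the inductive requirements. For $v\prec u$ define $p_v\colon\bL_u\to\bL_v^+[\nu]$ by $p_v(b)=b_{\ell_v}(v)$.

\begin{claim}
$\bL_u$ is complete, $\nu^+$-cc and of size ${\leq}\nu^{++}$. Each $p_v$ is $\nu$-complete.
\end{claim}

\begin{proof}[Proof of claim]
The coordinatewise meet of fewer than $\nu$ threads is a thread, so each $p_v$ is $\nu$-complete. If $\ell$ is zero or a successor, then $\bL_u\cong\bB_{\ell-1}$ and we are done. So let $\ell$ be a limit. Since $\ell<\nu$, the size and the chain condition are inherited from the $\bB_\eta$.

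For $\xi<\eta$ put $\pi_{\xi\eta}(y)=\pi_\eta(y)_\xi$. As $\pi_\eta(y)$ is a thread, $\pi_{\xi\zeta}\circ\pi_{\zeta\eta}=\pi_{\xi\eta}$ for $\xi<\zeta<\eta$. Given $X\subseteq\bL_u$, let
\[c_\eta=\bigvee_{b\in X}b_\eta\qquad\text{and}\qquad c^*_\xi=\bigvee_{\xi<\eta<\ell}\pi_{\xi\eta}(c_\eta).\]
We have $c_\zeta\leq\pi_{\zeta\eta}(c_\eta)$. So the terms of the second join increase with $\eta$, and $c^*_\xi\geq c_\xi$. By $\nu$-completeness,
\[\pi_{\xi\zeta}(c^*_\zeta)=\bigvee_{\zeta<\eta<\ell}\pi_{\xi\eta}(c_\eta)=c^*_\xi.\]
Thus $c^*$ is a thread and an upper bound for $X$. If the thread $d$ is another upper bound, then $d_\xi=\pi_{\xi\eta}(d_\eta)\geq\pi_{\xi\eta}(c_\eta)$ for all $\eta>\xi$. So $d\geq c^*$.
\end{proof}

\begin{claim}
Each $e_{wu}$ is a tame map into $\bL_u\rest a_{wu}$, and \textup{(a)} and \textup{(b)} hold.
\end{claim}

\begin{proof}[Proof of claim]
Let $\xi=\ell_w<\eta<\ell$, and let $j$ and $r$ be as in the definition of $\pi_\eta$. Then $j(x^\eta)(u\rest\eta)=e_{w,u\rest\eta}(x)$, and $r$ fixes this element. So $\pi_\eta(x^\eta)=e_{wu}(x)\rest\eta$. For $\eta\leq\xi$ the thread equation holds by definition. Hence $e_{wu}(x)$ is a thread. Also $p_w(a_{wu})=1$, so $a_{wu}\neq0$.

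A coordinate of a thread determines the earlier ones. So $b\leq b'$ if and only if $p_v(b)\leq p_v(b')$ for all $v$ with $\ell_v\geq\xi$. Consequently, an equation between threads, or an equation $b=\bigvee_ib_i$, holds as soon as it holds after applying each such $p_v$.

For such $v$, the map $p_v\circ e_{wu}$ is zero, or the inclusion $\bL_w^+\subseteq\bL_w^+[\nu]$, or $e_{wv}$ followed by the inclusions $\bL_v\subseteq\bL_v^+\subseteq\bL_v^+[\nu]$. In the last two cases it is a tame map into $\bL_v^+[\nu]\rest p_v(a_{wu})$, by induction and Lemma~\ref{tame}. Therefore $e_{wu}$ is a complete homomorphism into $\bL_u\rest a_{wu}$. It is tame by Lemma~\ref{tame}(3), because the top of $\bL_w^+$ is below $\nu$.

After applying $p_v$, the equations expressing (a) and (b) are immediate if $\ell_v=\xi$. If $\ell_v>\xi$, they are (a) and (b) for $v$.
\end{proof}

\begin{claim}
$\bL_u$ forces $\Phi(\nu)$.
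\end{claim}

\begin{proof}[Proof of claim]
We may again assume that $\ell$ is a limit. Let $b\neq0$ and $\gamma<\nu$, and pick $\eta\geq0$ with $b\rest\eta\neq0$. Then $j(b_\eta)(u\rest\eta)\neq0$, where $j$ is the ultrapower map by $U_\eta$. By elementarity there is $v\prec u$ with $\nu_v>\gamma$ and $p_v(b)\neq0$. Since $p_v(a_{vu})=1$, we get $b\wedge a_{vu}\neq0$.

So if $H\subseteq\bL_u$ is generic, the set $\{\nu_v\mid a_{vu}\in H\}$ is cofinal in $\nu$. By (a) it has size at most $\rho$, so $\nu$ is not regular in $W[H]$. By Lemma~\ref{tame}(1) applied to $e_{vu}$, the statement $\Phi(\nu_v)$ holds in $W[H]$ whenever $a_{vu}\in H$. Finally $2^\nu\leq\nu^{++}$ there, by the size and chain condition of $\bL_u$.
\end{proof}

This completes the recursion. Let $u$ be a node with $\nu_u=\kappa$ and $\ell_u=\rho$, and let $\xi<\rho$. For $w\prec u$ with $\ell_w=\xi$, the map $e_w\colon\bA\to\bL_w^+$ is locally in $D_\xi$. By (b), so is $(e_u)^{a_{wu}}=e_{wu}\circ e_w$. By (a), $e_u$ is locally in $D_\xi$.
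\end{proof}

\section{On the exact consistency strength}\label{sec:strength}

\begin{theorem}\label{main}
The following are equiconsistent over $\zfc$.
\begin{enumerate}
\item $\gch+\HH$.
\item $\Gal{\lambda}{\lambda^+}$ fails for every regular uncountable $\lambda$, and $2^\mu=\mu^{++}$ for every infinite cardinal $\mu$.
\item $\Gal{\kappa^+}{\kappa^{++}}$ fails for every singular cardinal $\kappa$.
\item $2^\mu>\mu^+$ for every infinite cardinal $\mu$.
\item $2^\kappa>\kappa^+$ for every singular strong limit cardinal $\kappa$.
\end{enumerate}
\end{theorem}

Clearly (2) implies (3) and (4), and (4) implies (5). By Galvin's theorem, (3) implies (5). So it suffices to get a model of (2) from a model of (1), and a model of (1) from a model of (5).

\subsection{The upper bound}\label{sec:upper}
Start with a countable model $V$ of (1), not necessarily well-founded, and form $W$. Generic extensions are understood as quotients of the structures of names. The argument below follows the pattern of Robinson's infinite forcing \cite{Rob}.

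First we need one segment. In $W$, take an inaccessible $\alpha$ and let $\bA_0$ be the regular open algebra of $\Col(\omega_1,\alpha)\times\bS(\omega,\alpha^+)$. It is $\alpha^+$-cc and has size ${\leq}\alpha^{++}$. By Lemma~\ref{sandwich} it preserves $\omega_1$, adds a bad sequence of length $\alpha^+$ on $\omega_1$, and forces $2^\omega\leq\alpha^+=\omega_2$. So it is a segment with top $\alpha$.

Since $W$ is countable, we can build, outside $W$, a sequence of morphisms $\bA_0\to\bA_1\to\cdots$, with composites $e_{nm}\colon\bA_n\to\bA_m$, such that:
\begin{itemize}
\item[$(\ddagger)$] for every $n$ and every $W$-definable dense open class $D$ of morphisms with domain $\bA_n$, some $e_{nm}$ belongs to $D$.
\end{itemize}
Let $\alpha_n$ be the top of $\bA_n$. By Lemma~\ref{tame}(5) and $(\ddagger)$, the $\alpha_n$ are cofinal in the ordinals of $W$. Put
\[H_n=\{a\in\bA_n\mid\exists m\ e_{nm}(a)=1\}.\]
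For a maximal antichain of $\bA_n$, the morphisms that send one of its members to $1$ form a dense open class, by Lemma~\ref{tame}(4). So $H_n$ is $W$-generic. Also $H_n=e_{nm}^{-1}[H_m]$, so $W[H_n]$ is an inner model of $W[H_m]$. Let
\[\mathfrak M=\bigcup_{n<\omega}W[H_n].\]
By Lemma~\ref{tame}(1), $\mathfrak M$ and $W[H_n]$ have the same subsets of $\alpha_n^{++}$.

\begin{lemma}
$\mathfrak M\models\zfc$.
\end{lemma}

\begin{proof}
Each $x\in\mathfrak M$ has size ${\leq}\alpha_n$ in some $W[H_n]$, and it gains no subsets afterwards. This gives Power Set and Choice. Extensionality, Foundation, Pairing, Union and Infinity are immediate. It remains to prove Separation and Collection.

A morphism $e$ acts on names, and $\|\psi(e\vec x)\|=e(\|\psi(\vec x)\|)$ for atomic $\psi$. For a segment $\bA$ and $\bA$-names $\vec x$, define $\bA\Vdash^*\psi(\vec x)$ by recursion on the formula $\psi$:
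\begin{itemize}
\item for atomic $\psi$, it means $\|\psi(\vec x)\|=1$;
\item $\bA\Vdash^*\psi\wedge\chi$ if $\bA\Vdash^*\psi$ and $\bA\Vdash^*\chi$;
\item $\bA\Vdash^*\exists y\,\psi(y,\vec x)$ if $\bA\Vdash^*\psi(\dot y,\vec x)$ for some $\bA$-name $\dot y$;
\item $\bA\Vdash^*\neg\psi(\vec x)$ if there is no morphism $e\colon\bA\to\bB$ with $\bB\Vdash^*\psi(e\vec x)$.
\end{itemize}
For each $\psi$ this relation is definable in $W$ and persists along morphisms. The morphisms $e\colon\bA\to\bB$ such that $\bB\Vdash^*\psi(e\vec x)$ or $\bB\Vdash^*\neg\psi(e\vec x)$ form a dense open class. So by induction on $\psi$, using $(\ddagger)$ for negations, we have for $\bA_n$-names $\vec x$:
\begin{equation}\label{truth}
\mathfrak M\models\psi(\vec x^{H_n})\iff\bA_m\Vdash^*\psi(e_{nm}\vec x)\text{ for some }m\geq n.
\end{equation}

Let $x\in\mathfrak M$, and let $\psi(z,y)$ be a formula with parameters, which we suppress. Choose $n$ such that $x$ and the parameters lie in $W[H_n]$, and such that $x\subseteq\{\dot x_\xi^{H_n}\mid\xi<\alpha_n\}$ for a sequence of names in $W$. Let $D_\xi$ be the dense open class of those $e\colon\bA_n\to\bB$ for which
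\[\bB\Vdash^*\exists y\,\psi(e\dot x_\xi,y)\qquad\text{or}\qquad\bB\Vdash^*\neg\exists y\,\psi(e\dot x_\xi,y).\]
The class of morphisms that are locally in every $D_\xi$ is open. It is also dense: given $e\colon\bA_n\to\bB$, apply Theorem~\ref{limit} to $\bB$ and the classes $\{f\mid f\circ e\in D_\xi\}$. So it contains some $e_{nm}$.

In $W$, choose for each $\xi$ a maximal antichain $X_\xi\subseteq\bA_m$ of elements $b$ with $(e_{nm})^b\in D_\xi$. For each $b\in X_\xi$ for which the first alternative holds, choose a witnessing name $\dot y_{\xi,b}$. Let $b_\xi$ be the member of $X_\xi\cap H_m$.

Some $e_{mm'}$ sends $b_\xi$ to $1$, and so restricts to a morphism on $\bA_m\rest b_\xi$. By persistence and \eqref{truth}, $\mathfrak M\models\exists y\,\psi(\dot x_\xi^{H_n},y)$ if and only if the first alternative holds for $b_\xi$, and in that case $\dot y_{\xi,b_\xi}^{H_m}$ is a witness. The sequence $\langle b_\xi\mid\xi<\alpha_n\rangle$ lies in $W[H_m]$. Hence $W[H_m]$ contains the set $\{z\in x\mid\mathfrak M\models\exists y\,\psi(z,y)\}$, and a set of witnesses for its members. This gives both schemes.
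\end{proof}

Each $\Phi(\alpha_n)$ persists from $W[H_n]$ to $\mathfrak M$. So in $\mathfrak M$ Galvin's property fails at every regular uncountable cardinal, and $2^\mu\leq\mu^{++}$ for every infinite $\mu$. By Galvin's theorem $2^\mu\neq\mu^+$. Thus $\mathfrak M$ is a model of (2).

\subsection{The lower bound}
We first compare $\HH$ with the hypothesis of \cite{BGGP}, by a standard reflection argument.

\begin{proposition}\label{weaker}
If $\gch$ holds and $\kappa$ is $(\kappa+3)$-strong, then $V_\kappa\models\zfc+\gch+\HH$.
\end{proposition}

\begin{proof}
Let $j\colon V\to M$ witness the assumption. Let $E$ be the derived $(\kappa,\kappa^{++})$-extender, and $k\colon\Ult(V,E)\to M$ the factor map. Then $E$ is strong, and $k$ fixes every subset of $\kappa^{++}$ in its domain.

Call $X\subseteq\kappa^{++}$ \emph{captured} if it lies in the ultrapower by some strong extender on $\kappa$. This is absolute between $V$ and $M$, as they have the same $H(\kappa^{+3})$. Suppose that some set is not captured. By elementarity, $\Ult(V,E)$ contains a set $X$ which it regards as not captured. Then $k(X)=X$ is not captured in $M$, although $E$ captures it. So every set is captured.

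Fewer than $\kappa$ many strong extenders can be coded by one subset of $\kappa^{++}$. So for every $\delta<\kappa$ we can build a Mitchell increasing $\delta$-sequence of them by recursion. The same is true in $M$, and hence at stationarily many cardinals below $\kappa$.
\end{proof}

Suppose there is no sharp for an inner model with a strong cardinal, and let $\mathcal K$ be the core model. Write $o(\kappa)$ for the order type of the total extenders with critical point $\kappa$ on the sequence of $\mathcal K$. We use the case $\lambda=\kappa^{++}$ of \cite[Theorem~1(1)]{GM}.

\begin{theorem}[Gitik--Mitchell]\label{GM}
Under this assumption, if $\kappa$ is a strong limit cardinal with $\omega_1<\cf(\kappa)=\delta<\kappa$ and $2^\kappa\geq\kappa^{++}$, then $o(\kappa)\geq\kappa^{++}+\delta$.
\end{theorem}

Now work in a model of (5). If the sharp exists, there is an inner model of $\gch$ with a strong cardinal, and Proposition~\ref{weaker} gives a model of (1). Otherwise we show that $\mathcal K$, which satisfies $\gch$, also satisfies $\HH$.

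Let $C$ be a club class definable in $\mathcal K$ and let $\delta$ be an ordinal. We may assume that $\delta>\omega_1$ is regular. Choose a strong limit cardinal $\kappa\in C$ with $\cf(\kappa)=\delta<\kappa$. By (5) and Theorem~\ref{GM}, $o(\kappa)\geq(\kappa^{++})^{\mathcal K}+\delta$.

Work in $\mathcal K$. For $\xi<\delta$, let $E^*_\xi$ be the total extender on $\kappa$ in position $\kappa^{++}+1+\xi$. Its index exceeds $\kappa^{++}$. By coherence, $\Ult(\mathcal K,E^*_\xi)$ agrees with $\mathcal K$ below that index, so it includes $H(\kappa^{++})$. Let $E_\xi$ be the derived $(\kappa,\kappa^{++})$-extender. The factor map $k\colon\Ult(\mathcal K,E_\xi)\to\Ult(\mathcal K,E^*_\xi)$ fixes all ordinals ${\leq}\kappa^{++}$. Hence $E_\xi$ is strong, and $k$ fixes every subset of $H(\kappa^{++})$ in its domain.

For $\zeta<\xi$, the extender $E_\zeta$ is definable in $\Ult(\mathcal K,E^*_\xi)$ from $\kappa$, $\zeta$ and the extender sequence. So it lies in the range of $k$, and therefore in $\Ult(\mathcal K,E_\xi)$. Thus $\langle E_\xi\mid\xi<\delta\rangle$ is Mitchell increasing. This proves $\HH$ in $\mathcal K$ and completes the proof of Theorem~\ref{main}. \qed

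\medskip

The model $\mathfrak M$ has no weakly inaccessible cardinals, whereas Galvin's theorem excludes only strongly inaccessible ones.

\begin{question}
Can Galvin's property fail at every regular uncountable cardinal in a model with a weakly inaccessible cardinal?
\end{question}

\end{document}
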